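# Macroscopic cycles and the Poisson–Dirichlet law for spatial random permutations of the lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study permutations of the torus $(\mathbb Z/L\mathbb Z)^d$ with weight $\exp(-\alpha\sum_x|\pi(x)-x|^2)$. For $d\ge3$ and every sufficiently small fixed $\alpha>0$, we prove that macroscopic cycles occur with high probability and that mesoscopic cycles carry no mass. We also prove that the normalized lengths of the long cycles converge to the Poisson–Dirichlet law. The result holds for a general class of jump weights, and the proof does not use reflection positivity.

## 1. Introduction

Let $V=(\mathbb Z/L\mathbb Z)^d$ and $N=L^d$, and let $|\cdot|$ be the Euclidean torus norm. Fix a continuous nondecreasing $\xi:[0,\infty)\to[0,\infty)$ with $\liminf_{t\to\infty}\xi(t)/t>0$. For $W>0$, let $a$ be the probability distribution on $V$ proportional to $e^{-\xi(|x|/W)}$. Put $A_{xy}=a(x-y)$ and
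$$\mathbb P(\pi)=\frac1{\operatorname{per}A}\prod_{x\in V}A_{x,\pi(x)} .$$
The main example is $\xi(t)=t^2$, with $\alpha=W^{-2}$. This is the standard lattice model of spatial random permutations, which comes from Feynman's work on the Bose gas.

Let $\ell_1\ge\ell_2\ge\cdots$ be the cycle lengths. The Poisson–Dirichlet law $\mathrm{PD}(1)$ is the limit, as $k\to\infty$, of the ranked cycle lengths of a uniform permutation of $k$ points, divided by $k$ [14]. Its parts sum to one.

**Theorem 1.** *Let $d\ge3$. There is $W_0=W_0(d,\xi)$ such that the following hold for every fixed $W\ge W_0$.*

**(a) Long-range order.** *There is $c>0$ such that, for all large $L$ and all $x,y\in V$,*
$$\operatorname{per}A_{V\setminus\{x\},V\setminus\{y\}}\ge c\operatorname{per}A.$$

**(b) Macroscopic cycles.** $\displaystyle\lim_{\delta\downarrow0}\liminf_{L\to\infty}\mathbb P(\ell_1\ge\delta N)=1$.

**(c) Poisson–Dirichlet law.** *Let $m_L\to\infty$ with $m_L=o(N)$, and let $N_{\rm long}$ be the number of sites in cycles longer than $m_L$. Then $(\ell_i/N_{\rm long})_{i\ge1}$ converges in law to $\mathrm{PD}(1)$.*

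Since $m_L$ may grow arbitrarily slowly, cycles that are neither bounded nor macroscopic carry no mass. For large $\alpha$ only short cycles occur [2,4], so the theorem establishes the phase transition. We do not prove that $N_{\rm long}/N$ converges to a constant, and we do not reach the critical point.

### Previous results

Betz, Mühlbauer, Schäfer and Zeindler [1] motivate their study of permutations with constrained cycle lengths by this conjectured transition. It was observed numerically by Gandolfo, Ruiz and Ueltschi [4]. Statement (c), with this normalization, was conjectured by Grosskinsky, Lovisolo and Ueltschi [5]. Drogin and Hernández [6] prove localization in $d=1$ and list delocalization as a major open question. The closest rigorous results are the following.

* In the *annealed* model, where the positions are averaged over, the transition and the Poisson–Dirichlet law are due to Betz and Ueltschi [2]; see also Elboim and Peled [3]. These works use an exact solution that the lattice model lacks.
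* For nearest-neighbour weights, Taggi [7] proved long-range order, and Quitmann and Taggi [8] proved that the double-dimer model has macroscopic loops.
* Klippel, Taggi and Wu [9] proved long-range order for classes of reflection-positive weights, and a volume-order expected cycle length when the weights are also bipartite. Gaussian weights are not bipartite. They are not reflection positive either, since $\det(e^{-\alpha(i+j-1)^2})_{i,j=1,2}<0$.
* The Poisson–Dirichlet law is known for random transpositions on the complete graph (Schramm [10]) and for a directed model on asymmetric two-dimensional tori (Hammond and Helmuth [11]).
* For related models, Elboim and Sly [12] proved that the interchange process has infinite cycles in $d\ge5$, and [13] proves spontaneous magnetization for the quantum Heisenberg ferromagnet.

### Method

We add a monomer field, whose covariances define an electrical network. Real stability shows that lowering the field by a factor $t$ costs this network only a small power of $t$ (Sections 2–3). In $d\ge3$ the growth of capacity with scale beats this loss, which closes a bootstrap (Section 4). It follows that block averages of the monomer operators do not depend on the position of the block (Section 5). An exact exchangeability inside one block then gives the Poisson–Dirichlet law (Section 6).

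Stable polynomials and a downward induction on pinning also appear in [13]; the estimates here are different. The link between $O(2)$ symmetry and $\mathrm{PD}(1)$ is a known heuristic [15].

### Conventions

Constants $C,c$ depend only on $d$ and $\xi$. We choose a small $\varepsilon$, then a large $W$, and always take $L$ large in terms of $W$. Constants $C_\varepsilon,c_\varepsilon$ may also depend on $\varepsilon$. The symbol $\eta$ denotes a quantity $C\sqrt\varepsilon$ and may change from line to line.

For a matrix $B$, write $B[\rho]=\sum_{x,y}B_{xy}\rho_x\rho_y$. Products of functions are pointwise, and functions also act as diagonal matrices. Let $A_x$ be row $x$ of $A$, and let $Q(x,r)=\{z:|z-x|_\infty\le r\}$.

For some $\kappa=\kappa(d,\xi)\in(0,1)$,
$$a\le CW^{-d},\qquad a\ge cW^{-d}\text{ on }Q(0,3W),\qquad \sum_x a(x)e^{c|x|/W}\le C,\qquad a*a\ge\kappa a. \tag{1}$$
For the last bound, sum $a(y)a(x-y)$ over $|y|\le W$ if $|x|\le2W$. Otherwise sum over $|y-Wx/|x||\le W$, where $a(x-y)\ge a(x)$.

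## 2. The monomer polynomial

Define
$$Z(u,v)=\sum_{\substack{S,S'\subset V\\|S|=|S'|}}u^Sv^{S'}\operatorname{per}A_{V\setminus S,V\setminus S'},\qquad Z_0=Z(0,0),\qquad Z_{xy}=\partial_{u_x}\partial_{v_y}Z.$$
This counts matchings between a left and a right copy of $V$, with weights $u_x,v_y$ for unmatched vertices. It satisfies
$$Z(u,v)=Z(v,u)=Z(tu,v/t). \tag{2}$$

A polynomial is *stable* if it does not vanish when all its variables lie in the open upper half-plane. Its partial derivatives are then stable or zero. We use two published theorems.

* **Heilmann–Lieb [16].** For any nonnegative matrix $A$, $Z(u,v)\ne0$ when all variables have positive real part.
* **Brändén [17].** A real multi-affine stable polynomial $P$ satisfies $\partial_iP\,\partial_jP-P\,\partial_i\partial_jP\ge0$ at all real points.

By the first theorem and homogeneity, $P(u,\hat v)=Z(u,1/\hat v)\prod_y\hat v_y$ is stable.

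**Lemma 2.** *Let $P$ be homogeneous, multi-affine and stable, with nonnegative coefficients. Put $p_i=\partial_i\log P$ and $\Delta_{ij}=-\partial_i\partial_j\log P$. Fix a positive point $\zeta$ and a real vector $\vartheta$. Primes denote derivatives along $\zeta+s\vartheta$ at $s=0$. Then $(\log P)''\le0$, and for $i\ne j$:*

1. $0\le p_i''\le-2p_i(\log P)''$.
2. $p_i''\le2\sum_k\Delta_{ik}\vartheta_k^2/\zeta_k$.
3. $\Delta_{ij}''\ge-2\sqrt{\Delta_{ij}p_i''p_j''}$ *and* $|\Delta_{ij}'|\le\sqrt{2\Delta_{ij}p_ip_j''}$.
4. *If $\vartheta\ge0$, then* $|\Delta_{ij}'|\le2\sqrt{\Delta_{ij}p_i'p_j'}$.

*Proof.* Stability gives $\operatorname{Im}p_i\le0$ when all variables lie in the upper half-plane. A real rational function that maps the upper half-plane into the closed lower half-plane has the form
$$c_0-c_1t+\sum_\lambda\frac{a_\lambda}{t+\lambda},\qquad c_1,a_\lambda\ge0,\quad\lambda\in\mathbb R. \tag{3}$$
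By stability, $P(t\zeta+\vartheta)=P(\zeta)\prod_k(t+\lambda_k)$ with real $\lambda_k$. These are nonnegative if $\vartheta\ge0$. Thus $-(\log P)''=\sum_k\lambda_k^2$. On the line $t\zeta+\vartheta$,
$$p_i=\sum_\lambda\frac{a_\lambda}{t+\lambda},\qquad p_j=\sum_\lambda\frac{b_\lambda}{t+\lambda},\qquad a_\lambda,b_\lambda\ge0,$$
where $\lambda$ runs over the distinct $\lambda_k$.

We may assume $\partial_iP\neq0$. Then $\Delta_{ij}=p_ip_j-p_i\,\partial_j\log\partial_iP$, and the last factor also has the form (3). So $\Delta_{ij}$ has poles of order at most two, and its coefficient of $(t+\lambda)^{-2}$ is at most $a_\lambda b_\lambda$.

By Brändén's theorem, $P^2\Delta_{ij}$ is a nonnegative polynomial in $t$. It is therefore the squared modulus of a complex polynomial. Since $\Delta_{ij}$ vanishes at infinity, for real $t$ we get
$$\Delta_{ij}=\Big|\sum_\lambda \frac{c_\lambda}{t+\lambda}\Big|^2,\qquad |c_\lambda|^2\le a_\lambda b_\lambda.$$
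By homogeneity, at the point $\zeta+s\vartheta$,
$$p_i=\sum_\lambda\frac{a_\lambda}{1+s\lambda},\qquad p_j=\sum_\lambda\frac{b_\lambda}{1+s\lambda},\qquad \Delta_{ij}=\Big|\sum_\lambda\frac{c_\lambda}{1+s\lambda}\Big|^2 .$$
Items 1, 3 and 4 follow by differentiation and Cauchy–Schwarz. For the second derivative, use $(|q|^2)''\ge-2|q||q''|$.

For item 2, evaluate $p_i$ at the point with coordinates $s\zeta_k/(1-s\vartheta_k/\zeta_k)$. These lie in the upper half-plane when $s$ does, so the result has the form (3) in $s$. Its expansion is
$$\frac{p_i}s+p_i'+s\Big(\frac{p_i''}2-\sum_k\Delta_{ik}\frac{\vartheta_k^2}{\zeta_k}\Big)+O(s^2).$$
By (3), the coefficient of $s$ is nonpositive. ∎

For positive $u,v$, put
$$R_x=\partial_{u_x}\log Z,\qquad \bar R_y=\partial_{v_y}\log Z,\qquad G_{xy}=-\partial_{u_y}R_x,\qquad K_{xy}=\partial_{v_y}R_x .$$
In the notation of Lemma 2,
$$p_{u_x}=R_x,\qquad p_{\hat v_y}=v_y-v_y^2\bar R_y,\qquad\Delta_{u_xu_y}=G_{xy},\qquad\Delta_{u_x\hat v_y}=v_y^2K_{xy}.$$
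So $G$ is positive semidefinite, $K_{xy}\ge0$, and
$$0\le G_{xy}\le R_xR_y,\qquad K_{xy}\ge A_{xy}(R_x\bar R_y)^2. \tag{4}$$
For the last bound, write $Z=Z^\circ+A_{xy}Z_{xy}$, where $Z^\circ$ has the entry $(x,y)$ set to zero. Then $Z^2K_{xy}=(Z^\circ)^2K^\circ_{xy}+A_{xy}Z_{xy}^2$, with $K^\circ_{xy}\ge0$ and $Z_{xy}/Z\ge R_x\bar R_y$.

For a real vector $\rho$, let $\alpha_x=R_x''$ and $\beta_x=-\bar R_x''$, where the derivatives are in the direction $(\rho,0)$. Lemma 2(1) and (2) give
$$\partial_{u_x}G[\rho]=-\alpha_x,\quad \partial_{v_x}G[\rho]=\beta_x\ge0,\quad 0\le\alpha_x\le2R_xG[\rho],\quad \sum(u\alpha+v\beta)=2G[\rho]. \tag{5}$$
Each vertex is either unmatched or matched once. Hence
$$R_x\big(u_x+(A\bar R)_x\big)+\sum_yA_{xy}K_{xy}=1=\bar R_x\big(v_x+(AR)_x\big)+\sum_yA_{yx}K_{yx}. \tag{6}$$

From now on we evaluate at $u=v=h>0$, unless stated otherwise. There $R=\bar R$, the matrix $K$ is symmetric, and $\Delta_{\hat v_x\hat v_y}=h_x^2h_y^2G_{xy}$ for $x\ne y$. Put
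$$T=G+K,\qquad D_x=\sum_yA_{xy}K_{xy}.$$
Differentiating (2) gives the Ward identity
$$Th=R. \tag{7}$$
Thus $T_{xy}h_y/R_x$ is a reversible Markov kernel. For a real function $f$, put
$$\bar f=\frac{T(hf)}R,\qquad E_x=\frac1{R_x}\sum_yT_{xy}h_y(f_y-f_x)^2 .$$
The Dirichlet form of this kernel is
$$\mathcal E(f)=\tfrac12\sum hRE=\sum hRf^2-T[hf]=\tfrac12\partial_s^2\log Z(he^{sf},he^{-sf})\big|_{s=0}. \tag{8}$$

We will use the Schur test: if $B$ is symmetric, $\sum_y|B_{xy}|h_y\le t$ for all $x$, and $0\le b\le h$, then $\|b^{1/2}Bb^{1/2}\|\le t$.

## 3. Lowering the field

Call a field $h$ *regular* if $0<h\le\varepsilon$ and $D\le\varepsilon$ everywhere.

**Lemma 3.** *At a regular field:*

1. $R=1+O(\varepsilon)$.
2. *All entries of $T$ are at most $C$, and $D_x\le2G[A_x]$.*
3. $\sum_y|K_{xy}-G_{xy}|h_y\le\eta$ *for every $x$.*

*Proof.* (1) By (6), $1-\varepsilon\le R(h+AR)\le1$. Let $R$ attain its maximum $R^*$ at $x$, so that $(AR)_x\le1/R^*$. Average the inequality $(1-\varepsilon)/R\le\varepsilon+AR$ against $A_x$. Jensen's inequality and $a*a\ge\kappa a$ give
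$$(1-\varepsilon)R^*\le\varepsilon+(A^2R)_x\le\varepsilon+(1-\kappa)R^*+\kappa/R^*.$$
Hence $R^*\le1+C\varepsilon$. Also $R\ge(1-\varepsilon)/(\varepsilon+R^*)$.

(2) Lemma 2(4) gives
$$|\partial_{u_z}K_{xy}|\le2\sqrt{K_{xy}G_{xz}K_{zy}}. \tag{9}$$
By symmetry, the same bound with $x,y$ exchanged holds for $\partial_{v_z}K_{xy}$. Differentiate the right identity in (6) in $u_y$ and use Cauchy–Schwarz:
$$K_{xy}(h+AR)_x\le R_x(AG)_{xy}+2\sqrt{D_xK_{xy}(AG)_{xy}} .$$
Thus $K_{xy}\le2(AG)_{xy}$. With (4), this gives both claims.

(3) Let $|\rho|\le h$ and $\psi=(K-G)\rho$. Then $|\psi|\le R$, and $\psi$ is the derivative of $R$ in the direction $(\rho,\rho)$. By (7) and (9), the derivative of $D_x$ in this direction has modulus at most
$$4\sum_yA_{xy}\sqrt{K_{xy}}\sum_zh_z\sqrt{T_{xz}T_{yz}}\le\eta.$$
Differentiating (6) therefore gives $\|\psi+A\psi\|_\infty\le\eta$. Hence $(A^2-\kappa A)\psi=(1+\kappa)\psi+O(\eta)$. The matrix $A^2-\kappa A$ is nonnegative with row sums $1-\kappa$, so $\|\psi\|_\infty\le\eta$. For a given $x$, now take $\rho_y=\pm h_y$ with the sign of $K_{xy}-G_{xy}$. ∎

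The next lemma is the main estimate. It matters that the error terms have the small coefficient $\eta$.

**Lemma 4.** *Let a regular field move with velocity $\dot h=-b$, where $0<b\le h$ and $|\log b_x-\log b_y|\le3\varepsilon|x-y|/W$. Then $|\dot R|\le\eta$, and for all real $f$ and $\rho$,*
$$-\dot{\mathcal E}(f)\le\sum bR(f-\bar f)^2+\eta\sum bE, \tag{10}$$
$$\dot T[hf]\le\sum bR\bar f^2+\eta\,\mathcal E(f)+\sum\dot Rhf^2, \tag{11}$$
$$\dot G[\rho]\le3\sum b(G\rho)^2+\eta\,G[\rho]. \tag{12}$$

*Proof.* We have $\dot R=(G-K)b$, so Lemma 3(3) gives the first claim. By (1),
$$Ab=(1+O(\varepsilon))b,\qquad A(b^2)\le Cb^2. \tag{13}$$

*Proof of (10).* Let $\partial_s$ denote differentiation at $s=0$ along $(he^{sf},he^{-sf})$. Then $\partial_s\log R=-\bar f$ and $\partial_s\log\bar R=\bar f$. By (2), both logarithms have the same second derivative $q$. From (8),
$$-\dot{\mathcal E}(f)=\tfrac12\partial_s^2\sum b\big(e^{sf}R+e^{-sf}\bar R\big)=\sum bR\big((f-\bar f)^2+q\big).$$
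We must show that $\sum bRq\le\eta\sum bE$.

In the variables $\zeta=(u,\hat v)$, the curve has velocity $\zeta f$ and acceleration $\zeta f^2\ge0$. Put $m_i=\sum_k\Delta_{ik}\zeta_kf_k^2$. Apply items 1–3 of Lemma 2 to the velocity and item 4 to the acceleration. This gives
$$|\partial_s^2p_i|\le m_i,\qquad \partial_s^2\Delta_{ij}\ge-6\sqrt{\Delta_{ij}m_im_j}.$$
By (2), neither $q_x$ nor $\partial_s^2K_{xy}$ changes when a constant is added to $f$. Normalizing $f_x=0$ gives $|q_x|\le2E_x$. Normalizing $f_y=0$ keeps $v_y$ fixed, and gives
$$\partial_s^2K_{xy}\ge-6\Big(K_{xy}R_yE_y\sum_zT_{xz}h_z(f_z-f_y)^2\Big)^{1/2}.$$
The last sum is at most $C\big(E_x+E_y+(\bar f_x-\bar f_y)^2\big)$. Since $K_{xy}\le C$, Young's inequality yields
$$-\partial_s^2K_{xy}\le\tfrac12(\bar f_x-\bar f_y)^2+C\sqrt{K_{xy}}\,(E_x+E_y).$$

Now differentiate the left identity in (6) twice:
$$h_xR_x\big(q_x+(f_x-\bar f_x)^2\big)+\sum_yA_{xy}R_xR_y\big(q_x+q_y+(\bar f_x-\bar f_y)^2\big)=-\sum_yA_{xy}\partial_s^2K_{xy}.$$
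As $R_xR_y\ge1/2$, the squares can be discarded:
$$R_x(h+AR)_xq_x+R_x\sum_yA_{xy}R_yq_y\le C\sum_yA_{xy}\sqrt{K_{xy}}\,(E_x+E_y).$$
Multiply by $b_x$ and sum over $x$. By (13) and $|q|\le2E$, the left side becomes $2\sum bRq+O(\varepsilon)\sum bE$. By Cauchy–Schwarz, (13) and $D\le\varepsilon$, the right side is at most $\eta\sum bE$. This proves (10).

*Proof of (11).* By (8),
$$\dot{\mathcal E}(f)=-\sum bR(f^2-2f\bar f)+\sum\dot Rhf^2-\dot T[hf].$$
Insert (10) and use $\sum bE\le C\mathcal E(f)$.

*Proof of (12).* By (5), $\dot G[\rho]=\sum b(\alpha-\beta)$. Let primes denote derivatives in the direction $(\rho,0)$, and put $\bar D_x=\sum_yA_{yx}K_{yx}$. Lemma 2(3) and Cauchy–Schwarz give
$$|\bar D'|\le\eta\sqrt\beta,\qquad-\bar D''\le\eta(A\alpha+\beta).$$
The first two derivatives of the right identity in (6) are
$$(K\rho)(h+AR)=R\,(AG\rho)-\bar D',$$
$$R\,(A\alpha)=\beta(h+AR)+2(K\rho)(AG\rho)-\bar D''.$$
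Hence $A\alpha\le(1+\eta)\beta+(2+\eta)(AG\rho)^2$. Multiply by $b$ and sum. Then (12) follows from (13), Jensen's inequality, and the bound $\sum b(\alpha+\beta)\le2G[\rho]$ from (5). ∎

## 4. The bootstrap

Let $\mathcal H$ be the set of positive functions $H$ on $V$ with
$$\max H\ge1,\qquad|\log H_x-\log H_y|\le\varepsilon|x-y|/W .$$
The *field of $H$* is $h=\varepsilon H/(1+H)$. Call $H\in\mathcal H$ *good* if every $H'\in\mathcal H$ with $H'\ge H$ has a regular field. We will show that every $H\in\mathcal H$ is good.

For a set $Q$, let $\chi_Q(z)=e^{-\varepsilon\operatorname{dist}(z,Q)/W}$. If $H\in\mathcal H$, then $H+\chi_Q\in\mathcal H$, and its field is $h+\mu$ with
$$\mu=\frac{\varepsilon\chi_Q}{(1+H)(1+H+\chi_Q)} .$$
The *flow for $Q$* is the family of fields $h^\tau=h+e^{-\tau}\mu$, $\tau\ge0$. It has $b=e^{-\tau}\mu$, and $h^0\ge\varepsilon/2$ on $Q$.

For $t\ge1$, the condition $H_y\le tH_x$ is equivalent to $h_y\le th_x/(1+(t-1)h_x/\varepsilon)$. The right side is concave in $h_x$. So each $h^\tau$ is the field of an element of $\mathcal H$ that dominates $H$. If $H$ is good, Lemma 4 therefore applies along the whole flow.

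**Proposition 5.** *Let $H$ be good, with field $h$. Let $r\ge W$, $Q=Q(x,r)\cup Q(y,r)$, and $S=\{z\in Q:h_z\ge r^{-d-1}\}$. Then for all $f$,*
$$\min_{t\in\mathbb R}\sum_Sh(f-t)^2\le r^{1/4}(r/W)^2\,\mathcal E_h(f).$$

The bound does not depend on the distance between $x$ and $y$.

*Proof.* We prove the statement at radius $r$, assuming that either $r^2\ge L$ or the statement holds at radius $r^2$ for every good $H$. Downward induction then finishes the proof. We may assume $|S|\ge2$.

Run the flow for $Q'=Q(x,r^2)\cup Q(y,r^2)$, so that $\|\mu\|_1\le C_\varepsilon r^{2d}$. Let $\Lambda(\tau)$ be the best constant in
$$\min_t\sum_Sh(f-t)^2\le\Lambda(\tau)\,\mathcal E_{h^\tau}(f).$$

*Initial bound.* At time zero, (4) shows that the conductance $h^0_zh^0_{z'}T_{zz'}$ is at least $c_\varepsilon W^{-d}$ whenever $z,z'\in Q'$ and $|z-z'|_\infty\le W$. Write $f_B$ for the mean of $f$ on $B$. For a cube $B\subset Q'$ of radius $s\ge W$,
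$$\sum_B(f-f_B)^2\le C_\varepsilon(s/W)^2\mathcal E_{h^0}(f). \tag{14}$$
To see this, partition $B$ into boxes with sides between $W/4$ and $W/2$, and apply the usual Poincaré inequality to the box means.

By (14), the means on concentric cubes of radii $s$ and $s'\in[s,2s]$ differ by at most $C_\varepsilon s^{1-d/2}W^{-1}\mathcal E_{h^0}(f)^{1/2}$. Since $d\ge3$, summing over dyadic scales gives
$$(f_{Q(x,r)}-f_{Q(x,r^2)})^2\le C_\varepsilon r^{2-d}W^{-2}\mathcal E_{h^0}(f),$$
and likewise at $y$. If $r^2\ge L$, the two large cubes coincide. Otherwise the induction hypothesis, applied to $H+\chi_{Q'}$, gives
$$(f_{Q(x,r^2)}-f_{Q(y,r^2)})^2\le C_\varepsilon r^{9/2-2d}W^{-2}\mathcal E_{h^0}(f).$$
As $9/2-2d\le2-d$, these bounds and (14) give $\Lambda(0)\le C_\varepsilon(r/W)^2$.

*Evolution.* By duality, $\Lambda(\tau)$ is the maximum of $\mathcal E_{h^\tau}(f)$ over the solutions of
$$h^\tau R(f-\bar f)=\rho,\qquad\operatorname{supp}\rho\subset S,\qquad\sum\rho=0,\qquad\sum\rho^2/h=1.$$
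For fixed $\rho$, the derivative of this energy is $-\dot{\mathcal E}(f)$. Apply (10) to a maximizer. For almost every $\tau$,
$$\dot\Lambda\le2\min(1,e^{-\tau}r^{d+1})+\eta\sum bE.$$
We have $\sum bE\le C\Lambda$. Also, $f$ is harmonic outside $S$, so the maximum principle gives $E\le(\operatorname{osc}_Sf)^2\le4r^{d+1}\Lambda^2$. Therefore
$$\dot\Lambda\le2+\eta\Lambda,\qquad\dot\Lambda\le C_\varepsilon e^{-\tau}r^{3d+1}(1+\Lambda)^2.$$

Use the first inequality until $\tau_*=(3d+6)\log r$. For small $\varepsilon$ and large $W$, it gives $1+\Lambda(\tau_*)\le\frac12r^{1/4}(r/W)^2$. By the second, $(1+\Lambda)^{-1}$ decreases by at most $C_\varepsilon r^{-5}$ afterwards. So $1+\Lambda$ at most doubles. Let $\tau\to\infty$. ∎

Put $r_0=W^{1+1/(20d)}$.

**Proposition 6.** *Let $H$ be good, with field $h$. Let $r\ge r_0$ and $Q=Q(x,r)\cup Q(y,r)$. The inequality*
$$G_h[\rho]\le C_\varepsilon r^{d-1/8}\sum\rho^2 \tag{15}$$
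*holds on a subspace of codimension at most one of the functions supported on $Q\cap\{H\le2\}$. If $r=r_0$ and $H_y\ge1$, it holds for all such functions.*

*Proof.* Put $j=2$ in the general case and $j=1$ in the special case. Run the flow for $Q$, and define
$$M=R-b^{1/2}Tb^{1/2}.$$
Let $\gamma$ be the $j$-th smallest eigenvalue of $M$. Let $\omega$ be the $j$-th largest eigenvalue of $b^{1/2}Gb^{1/2}$. Both matrices are analytic in $\tau$, so first-order perturbation theory gives $\dot\gamma$ and $\dot\omega$ for almost every $\tau$.

For any $\varphi$, set $f=b^{1/2}\varphi/h^\tau$. By (8),
$$M[\varphi]=\mathcal E(f)+\sum R\,(1-b/h^\tau)\varphi^2. \tag{16}$$
So $M$ is positive semidefinite. The Schur test gives $\|M\|\le C$.

*Step 1: $\gamma(0)\ge r^{-5/2}$.* Apply Proposition 5 to $H+\chi_Q$ at radius $2r$. Let $S$ be the resulting set and $\Lambda=(2r)^{1/4}(2r/W)^2$.

If $j=2$, impose the linear condition $\sum_Sh^0f=0$. Then $\sum_Sh^0f^2\le\Lambda M[\varphi]$.

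If $j=1$, then on $Q(y,W)\subset S$ we have $H\ge1/2$, and hence $1-\mu/h^0\ge1/3$. By (16), $\sum_{Q(y,W)}h^0f^2\le CM[\varphi]$. This bounds the minimizing constant $t$ in Proposition 5, and gives $\sum_Sh^0f^2\le C(r/W)^d\Lambda M[\varphi]$ for every $\varphi$.

Since $\varphi^2=h^0f^2+(1-\mu/h^0)\varphi^2$, the same bounds hold for $\sum_S\varphi^2$, up to a constant.

Outside $S$, either $\mu\le(2r)^{-d-1}$ at a site of the enlarged cubes, or the distance to $Q$ is at least $r$. As $r\ge r_0$, the sum $\sum_{S^c}\mu$ is arbitrarily small for large $W$. The entries of $T$ are bounded, so
$$\tfrac12\|\varphi1_{S^c}\|_2^2\le M[\varphi1_{S^c}]\le2M[\varphi]+C\|\varphi1_S\|_2^2.$$
In both cases we obtain $\|\varphi\|_2^2\le r^{5/2}M[\varphi]$ on a subspace of codimension $j-1$.

*Step 2: $\gamma$ grows.* Let $\varphi$ be a unit eigenvector for $\gamma$. Then $T[h^\tau f]=\sum R\varphi^2-\gamma$ and $b^{1/2}R\bar f=(R-\gamma)\varphi$. By (11), (16) and $|\dot R|\le\eta$,
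$$\begin{aligned}\dot\gamma&=\sum\dot R\varphi^2+T[h^\tau f]-\dot T[h^\tau f]\\&\ge\gamma-\gamma^2\sum\frac{\varphi^2}R-\eta\mathcal E(f)+\sum\dot R\Big(1-\frac b{h^\tau}\Big)\varphi^2\\&\ge(1-\eta)\gamma-(1+\eta)\gamma^2.\end{aligned}$$
Hence $1/\gamma(\tau)\le1+\eta+r^{5/2}e^{-(1-\eta)\tau}$. At $\tau_1=\frac{11}4\log r$ this gives $\gamma\ge0.9$.

*Step 3: $\omega$ decays.* We have
$$2b^{1/2}Gb^{1/2}=R-M-b^{1/2}(K-G)b^{1/2}.$$
By Lemma 3 and the Schur test, $\omega(\tau_1)\le0.1$. By (12),
$$\dot\omega\le-\omega+3\omega^2+\eta\omega,$$
which is at most $-\omega/2$ while $\omega\le0.1$. So $\omega\le r^{-1/8}$ at $\tau_2=d\log r$. At that time $b\ge\varepsilon r^{-d}/12$ on $Q\cap\{H\le2\}$. This proves (15) for the field $h^{\tau_2}$, in codimension at most $j-1$.

Finally, (5) gives $\dot G[\rho]\le4\|b\|_1G[\rho]$, and $\int_{\tau_2}^\infty\|b\|_1\,d\tau\le C_\varepsilon$. So (15) also holds at $h$. ∎

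**Proposition 7.** *Every $H\in\mathcal H$ is good.*

*Proof.* For $s\in[0,1]$, let $\mathcal D(s)$ be the supremum of $\max_xD_x$ over $H\in\mathcal H$ with $H\ge s$. On a fixed torus, $\mathcal D$ is continuous. Indeed, $\mathcal H$ is closed under $H\mapsto\max(H,s)$, and $D$ is uniformly continuous in $h\in[0,\varepsilon]^V$.

By (6), $R\le1/h$. With (1) and (7), this gives $\mathcal D(1)\le C\varepsilon^{-2}W^{-d}\le\varepsilon/2$.

Suppose $\mathcal D(s)\le\varepsilon$. Then every $H\in\mathcal H$ with $H\ge s$ is good. Fix such an $H$ and a site $x$, and choose $y$ with $H_y\ge1$. Write $A_x=\rho_1+\rho_2+\rho_3$, where $\rho_1$ is the part on $Q(x,r_0)\cap\{H\le2\}$, $\rho_2$ is the part on $\{H>2\}$, and $\rho_3$ is the rest.

* Proposition 6 gives $G[\rho_1]\le C_\varepsilon W^{1/20-1/8}$.
* The Schur test and (7) give $G[\rho_2]\le2\sum\rho_2^2/h\le C_\varepsilon W^{-d}$.
* By (1) and (4), $G[\rho_3]\le2\|\rho_3\|_1^2\le Ce^{-cr_0/W}$.

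Since $G$ is positive semidefinite, Lemma 3(2) gives $D_x\le\varepsilon/2$ for large $W$. Thus $\mathcal D(s)\le\varepsilon$ implies $\mathcal D(s)\le\varepsilon/2$. By continuity, $\mathcal D(0)\le\varepsilon/2$. ∎

## 5. Order at zero field

Now fix $\varepsilon$ and $W$. From here on, constants may depend on them.

By (6), $a(0)R_x^2\le1$ at every field $h>0$. Hence $Z(h,h)\le Z_0e^{C\|h\|_1}$. For complex $u,v$, take $h=t|u|+|v|/t$, use (2), and optimize over $t$:
$$|Z(u,v)|\le Z_0\exp\Big(C\sqrt{\|u\|_1\|v\|_1}\Big). \tag{17}$$
By Cauchy's estimates, partial derivatives of $Z/Z_0$ of any fixed order are bounded on bounded subsets of $\ell^1$, uniformly in $L$.

**Proof of Theorem 1(a).** Let $h$ be the field of $\chi_{\{0\}}$. It is regular, so
$$Z_{xy}(h,h)\ge R_xR_yZ(h,h)\ge Z_0/2.$$
It also decays exponentially. By the derivative bound, there is a fixed cube $B$ with $Z_{xy}(h1_B,h1_B)\ge Z_0/4$ for all $x,y$.

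Each term of this polynomial has equally many additional unmatched left and right vertices, all in $B$. Match them by a fixed rule. This map is boundedly many-to-one and reduces the weight by at most a bounded factor. Hence $Z_{xy}(h1_B,h1_B)\le CZ_{xy}(0,0)$. ∎

For an integer $r$, let $\theta_z$ be the uniform probability distribution on $Q(z,r)$. Put
$$\Phi_z=\sum_x\theta_z(x)\partial_{u_x},\qquad\bar\Phi_z=\sum_x\theta_z(x)\partial_{v_x}.$$
For a differential operator $\mathcal O$, write $\langle\mathcal O\rangle=(\mathcal OZ)(0,0)/Z_0$. A monomial has bracket zero unless it has equally many factors $\Phi$ and $\bar\Phi$. Let $c_k=\langle\Phi_0^k\bar\Phi_0^k\rangle$. By Theorem 1(a) and (17),
$$c_1\ge c>0,\qquad c_k\le C^k. \tag{18}$$

**Proposition 8.** *For every $k$,*
$$\lim_{r\to\infty}\limsup_{L\to\infty}\max_{z_1,\dots,z_{2k}}\big|\langle\Phi_{z_1}\cdots\Phi_{z_k}\bar\Phi_{z_{k+1}}\cdots\bar\Phi_{z_{2k}}\rangle-c_k\big|=0 .$$

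*Proof.* Take any sequence with $r\to\infty$, $L\ge3r$, and arbitrary points $z_i$. Let $h$ be the field of
$$H=\chi_{\{0\}}+r^{-d}\sum_i\chi_{Q(z_i,r)}.$$
For large $r$ we have $H\le2$, $\|h\|_1\le C_k$ and $h\ge c\theta_{z_i}$. By (17), along a subsequence the functions
$$Z\Big(s_0h+\sum_is_i\theta_{z_i},\ t_0h+\sum_it_i\theta_{z_i}\Big)\Big/Z_0$$
converge locally uniformly to an entire function $F(s,t)=F(t,s)$.

Fix $i\ne j$ in $\{1,\dots,2k\}$. By Proposition 6, there is a real unit vector $(p,q)$ with $G_h[p\theta_{z_i}+q\theta_{z_j}]\le Cr^{-1/8}$. We may assume that $(p,q)$ converges. By (5), the same bound holds at every positive $(u,v)$ with $u\ge h$ and $v\le h$.

Put $\partial=p\,\partial_{s_i}+q\,\partial_{s_j}$, using the limiting vector. It follows that $\partial^2\log F=0$ on a nonempty real open set. So $F\,\partial^2F=(\partial F)^2$ everywhere. On each complex line in the direction $\partial$, the function $F$ is therefore zero or a pure exponential. By (17) it has order at most $1/2$ on that line, so it is constant there. Thus $\partial F\equiv0$.

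Let $m_{ij}=\partial_{s_i}\partial_{t_j}F(0)$. Then $m_{ij}=m_{ji}\ge0$, and $m_{ii}=m_{jj}>0$ by translation invariance and (18). The equations
$$pm_{ii}+qm_{ij}=0=pm_{ij}+qm_{jj}$$
force $p=-q$. So $\partial_{s_i}F=\partial_{s_j}F$, and by symmetry $\partial_{t_i}F=\partial_{t_j}F$. Comparing Taylor coefficients at zero proves the claim. ∎

## 6. The Poisson–Dirichlet law

In this section, limits are iterated. First $L\to\infty$ (as a limit superior), then $n\to\infty$ and $m\to\infty$ when these appear, and finally $r\to\infty$.

### 6.1 Weighted jumps

Give the cycles of $\pi$ independent fair signs, and let $\sigma_x$ be the sign of the cycle through $x$. Define
$$w_z(x)=\frac{\theta_z(x)\,\theta_z(\pi(x))}{A_{x,\pi(x)}},\qquad w(x)=\sum_zw_z(x).$$
For fixed $r$, $w(x)$ is a function of $\pi(x)-x$, bounded uniformly in $L$.

**Lemma 9.** *For all $z_1,\dots,z_k$ and $J\subset\{1,\dots,k\}$,*
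$$\mathbb E\sum_{x_1,\dots,x_k\ \mathrm{distinct}}\ \prod_iw_{z_i}(x_i)\prod_{i\in J}\sigma_{x_i}=\Big\langle\prod_{i\notin J}\Phi_{z_i}\bar\Phi_{z_i}\prod_{i\in J}\frac{\Phi_{z_i}^2+\bar\Phi_{z_i}^2}2\Big\rangle .$$

*Proof.* Fix $k$ links, where link $i$ has two labelled ends located at $x_i$ and $y_i$. A *path system* consists of:

* a pairing of the $2k$ ends;
* vertex-disjoint unoriented paths joining paired ends, with one-vertex paths allowed;
* a permutation of the remaining sites.

Its weight is the product of $A$ over its steps, divided by $Z_0$. The paths and links together form closed circuits.

Orient each path by choosing which of its labelled ends comes first. The oriented systems are exactly the terms of the brackets that have $\partial_v$ at first ends and $\partial_u$ at last ends. Consider
$$\Big\langle\prod_{i\notin J}(\partial_{u_{x_i}}\partial_{v_{y_i}}+\partial_{v_{x_i}}\partial_{u_{y_i}})\prod_{i\in J}(\partial_{u_{x_i}}\partial_{u_{y_i}}+\partial_{v_{x_i}}\partial_{v_{y_i}})\Big\rangle.$$
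This counts orientations that reverse direction exactly at the links in $J$. A circuit has two such orientations if it contains an even number of these links, and none otherwise.

The same count results from orienting each circuit coherently, in one of two ways, and multiplying by the mean of $\prod_{i\in J}\sigma_{x_i}$. Coherent orientations correspond to permutations that use the links, in either direction, as distinct jumps. The weights of these $k$ jumps are omitted. Average over $x_i,y_i\in Q(z_i,r)$ and divide by $2^k$. ∎

Define
$$X=\frac1N\sum_xw(x),\qquad Y=\frac1N\sum_xw(x)\sigma_x,$$
$$U_{k,j}=\frac1N\sum_z\sum_{x_1,\dots,x_k\ \mathrm{distinct}}\sigma_{x_1}\cdots\sigma_{x_j}\prod_{i=1}^kw_z(x_i).$$
A superscript $(n)$ means that the average over $V$ is replaced by the average over $Q(0,n)$.

Expand any mixed moment of $X,Y,X^{(n)},Y^{(n)}$ and $U_{k,j}$ as a sum over cube centres. For fixed $r$, boundary terms and terms in which cubes from different factors overlap contribute $O(1/n+1/N)$. Lemma 9 evaluates the remaining terms. Proposition 8 then lets us move all the centres to the origin. Consequently,
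$$\mathbb EX^k-c_k\to0, \tag{19}$$
$$U_{k,j}-X^{k-j}Y^j\to0,\qquad X^{(n)}-X\to0,\qquad Y^{(n)}-Y\to0\qquad\text{in }L^2. \tag{20}$$

**Lemma 10.** $\displaystyle\lim_{\delta\downarrow0}\limsup_{r\to\infty}\limsup_{L\to\infty}\mathbb P\big(X\notin[\delta,1/\delta]\big)=0$.

*Proof.* Suppose not. By (18) and (19), there is then a sequence $(r,L)$ along which $X$ converges in law to a bounded variable $X_\infty$ with an atom at zero. Its moments are $\lim c_k$, and its mean is positive. Put
$$g(t)=\sum_{k\ge0}\frac{\mathbb EX_\infty^k}{k!^2}\,t^k=\lim\frac{Z(\sqrt t\,\theta_0,\sqrt t\,\theta_0)}{Z_0}.$$
By the Heilmann–Lieb and Hurwitz theorems, all zeros of $g$ are real and negative. By (17), $g$ has order at most $1/2$.

With $J_0$ the Bessel function, as $t\to\infty$,
$$g(-t^2/4)=\mathbb EJ_0(t\sqrt{X_\infty})\to\mathbb P(X_\infty=0)>0.$$
So $g$ has finitely many zeros, and Hadamard's theorem makes it a polynomial. This is impossible, since all its coefficients are positive. ∎

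### 6.2 The weighted cycle masses

For a cycle $\Gamma$, put
$$p(\Gamma)=\frac1{NX}\sum_{x\in\Gamma}w(x),$$
with $p=0$ if $X=0$. Let $p_1\ge p_2\ge\cdots$ be these masses in decreasing order. We use the supremum norm on ranked sequences; ranking is a contraction for this norm.

**Proposition 11.** *The sequence $(p_i)$ converges in law to $\mathrm{PD}(1)$.*

*Proof.* Fix $k\ge2$ and $\delta>0$. By Lemma 10, there is a continuous, compactly supported $\psi:(0,\infty)\to[0,1]$ with $\mathbb E\psi(X)\ge1-\delta$ in the limit. Define a measure $\mathbb Q$ on tuples $(\pi,z,x_1,\dots,x_k)$, with distinct $x_i$, by the weights
$$\frac1N\,\psi(X)X^{-k}\,\mathbb P(\pi)\prod_iw_z(x_i).$$
Its $\pi$-marginal has density $\psi(X)X^{-k}U_{k,0}$ with respect to $\mathbb P$. By (20), this density is $\psi(X)+o(1)$ in $L^1$.

Let $\hat p(\Gamma)=\#\{i:x_i\in\Gamma\}/k$. The sum $\sum_\Gamma(\hat p(\Gamma)-p(\Gamma))^2$ is the average over the signs of $\big(\frac1k\sum_i\sigma_{x_i}-Y/X\big)^2$. By (20), its $\mathbb Q$-integral is
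$$\mathbb E\Big[\frac{\psi(X)}{X^k}\Big(\frac{U_{k,0}}k+\frac{k-1}kU_{k,2}-\frac{2Y}XU_{k,1}+\frac{Y^2}{X^2}U_{k,0}\Big)\Big]\le\frac1k+o(1). \tag{21}$$

Now permute the images $\pi(x_1),\dots,\pi(x_k)$ among themselves. This preserves $\mathbb P(\pi)\prod_iw_z(x_i)$ exactly. It changes $X$ by $O(1/N)$ for fixed $r$ and $k$. It composes the first-return permutation on $\{x_1,\dots,x_k\}$ with an arbitrary prescribed permutation.

Under normalized $\mathbb Q$, the first-return permutation is therefore asymptotically uniform. Its cycle lengths divided by $k$ are the nonzero values of $\hat p$. By (21), the claim follows on letting $k\to\infty$ and $\delta\to0$. ∎

**Proof of Theorem 1(b).** We have $Xp_1\le C_r\ell_1/N$, where $C_r$ bounds $w$. Given $\delta>0$, Lemma 10 and Proposition 11 provide a fixed $r$ and a number $t>0$ with $\liminf_L\mathbb P(Xp_1\ge t)\ge1-\delta$. ∎

### 6.3 From masses to lengths

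It remains to show that all long cycles have the same mass per site. The argument is in the spirit of the indistinguishability theorem of Lyons and Schramm [18].

By the derivative bound after (17), $\mathbb P(\pi(x)=y)\le CA_{xy}$. So the jumps of both $\pi$ and $\pi^{-1}$ are tight. Every sequence of tori thus has a subsequence along which $(\pi,\sigma)$ converges locally to a stationary random permutation of $\mathbb Z^d$, with signs constant on orbits. It suffices to prove (c) along such a subsequence. Let $\mathbb E_\infty$ denote expectation in the limit, and let $\mathcal I$ be the translation-invariant $\sigma$-field.

*All infinite orbits have the same average weight.* Moving the origin to $\pi(0)$ is an invertible measure-preserving map, by stationarity and bijectivity. By Birkhoff's theorem, the forward and backward averages of $w$ along every orbit exist and agree almost surely.

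Exchanging $\pi(x)$ and $\pi(y)$ changes finite-volume probabilities by a positive ratio that depends only on these two jumps. So this exchange preserves null sets in the limit. If $x$ and $y$ lie on different infinite orbits, it joins the past of $x$ to the future of $y$. The two orbits must therefore have the same average.

Call the common value $\lambda$, with $\lambda=0$ if there is no infinite orbit. It is $\mathcal I$-measurable.

*Spatial averages.* Let $I$ be the indicator that the orbit of $0$ is infinite. Let $\tilde X,\tilde Y,\tilde\Sigma,\tilde\nu$ be the conditional means, given $\mathcal I$, of $w(0)$, $w(0)\sigma_0$, $\sigma_0$ and $I$ respectively.

Finite cycles have independent fair signs, so they contribute nothing to $\tilde Y$ or $\tilde\Sigma$. The variables $\sigma_0$ and $I$, and all $\mathcal I$-measurable variables, are invariant under moving the origin to $\pi(0)$. Hence
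$$\tilde Y=\lambda\tilde\Sigma,\qquad\tilde X=\lambda\tilde\nu+\mathbb E_\infty[w(0)(1-I)\mid\mathcal I].$$
It follows that
$$\mathbb E_\infty|\tilde X\tilde\Sigma-\tilde\nu\tilde Y|\le\mathbb E_\infty[w(0)(1-I)]=\lim_m\lim_L\mathbb E\Big[X\sum_{|\Gamma|\le m}p(\Gamma)\Big]. \tag{22}$$
The right side tends to zero as $r\to\infty$. Indeed, for each $k$ the integrand is at most $X(1-p_1-\dots-p_k)+kmC_r/N$. Now use Proposition 11, the bounded second moment of $X$, and the fact that $\mathrm{PD}(1)$ has total mass one.

**Proof of Theorem 1(c).** On the torus, let $\Sigma=\frac1N\sum_x\sigma_x$. Let $\nu_m$ be the fraction of sites in cycles longer than $m$. By translation invariance, convexity and (20),
$$\mathbb E|X\Sigma-\nu_mY|\le\mathbb E|X\Sigma^{(n)}-\nu_m^{(n)}Y|\le\mathbb E|X^{(n)}\Sigma^{(n)}-\nu_m^{(n)}Y^{(n)}|+o(1).$$
By local convergence and the ergodic theorem, the last expectation tends to the left side of (22) as $L$, $n$ and $m$ tend to infinity. So $\mathbb E|X\Sigma-\nu_mY|\to0$.

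Given $\pi$, we have
$$X\Sigma-\nu_mY=X\sum_\Gamma\sigma_\Gamma\Big(\frac{|\Gamma|}N-\nu_mp(\Gamma)\Big).$$
The mean absolute value of a sum with independent fair signs is at least the modulus of each coefficient. With Lemma 10, this gives
$$\sup_i|\ell_i/N-\nu_mp_i|\to0\quad\text{in probability}. \tag{23}$$

For fixed $m$ and $k$ and large $L$,
$$\frac1N\sum_{i\le k}\ell_i-\frac{km_L}N\le\frac{N_{\rm long}}N\le\nu_m .$$
By (23) and Proposition 11, letting $k\to\infty$ shows that $N_{\rm long}/N-\nu_m\to0$ in probability. By (b), $N_{\rm long}/N$ is bounded away from zero in probability. Dividing (23) by it gives $\sup_i|\ell_i/N_{\rm long}-p_i|\to0$ in probability. The sequence $(\ell_i/N_{\rm long})$ does not depend on $m$ or $r$, so Proposition 11 completes the proof. ∎
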